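\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,a4,amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\SL}{\textnormal{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\exn}{\operatorname{ex}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Residual girth beyond the $4/3$ bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of $2$. We show that the free product of $q+1$ groups of order $2$ has residual girth $O(q^{59n/80})$. Thus there are arbitrarily large $(q+1)$-regular Cayley graphs with $v$ vertices and girth at least $(80/59-o(1))\log_q v$. This exceeds the constant $4/3$ obtained for regular graphs in the 1980s. We also improve the lower bound of Lazebnik, Ustimenko and Woldar in Erd\H{o}s's girth problem.
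\end{abstract}
\maketitle

\section{Introduction}

Fix a group $\Gamma$ and a finite symmetric generating subset $S$, and write $|g|$ for the word length of $g$. The girth of a graph is the length of its shortest cycle. We are concerned with three quantities:
\begin{itemize}
\item the growth $b_{\Gamma,S}(n)$, which counts the elements of length $\le n$;
\item the residual girth $\sigma^\triangleleft_{\Gamma,S}(n)$, which is the least index of a normal subgroup whose nontrivial elements all have length $>n$;
\item for $d\ge 3$, the upper limit $\gamma_d$ of the ratio $\textnormal{girth}/\log_{d-1}v$, taken over finite $d$-regular graphs as the number $v$ of vertices tends to infinity.
\end{itemize}

One always has $b_{\Gamma,S}(n)\le\sigma^\triangleleft_{\Gamma,S}(2n)$. In the other direction, Bou-Rabee and Cornulier \cite{BC}, extending an assertion of Gromov \cite{Gro}, gave an exponential upper bound for the residual girth of every finitely generated linear group. This leaves open the base of the exponential, and finding it is an old problem even in the simplest case.

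Call $(\Gamma,S)$ \emph{arboreal of degree $d$} if $\Gamma$ is a free product of copies of $\Z$ and $\Z/2\Z$, the set $S$ consists of the standard generators and their inverses, and $\#(S)=d\ge 3$. The Cayley graph is then the $d$-regular tree. For $n\ge 2$, its quotient by a normal subgroup as above is a $d$-regular graph of girth $>n$. So an estimate $\sigma^\triangleleft_{\Gamma,S}(n)=O((d-1)^{cn})$ implies $\gamma_d\ge 1/c$.

Counting the vertices in a ball gives the Moore bound $\gamma_d\le 2$, and Erd\H{o}s and Sachs \cite{ES} proved that $\gamma_d\ge 1$. The inequality $\gamma_d\ge 4/3$ was obtained for $d=3$ by Weiss \cite{W}, using the sextet graphs of Biggs and Hoare \cite{BH}. It was obtained for $d-1$ an odd prime by Lubotzky, Phillips and Sarnak \cite{LPS} and by Margulis \cite{Ma}, and for $d-1$ an odd prime power by Morgenstern \cite{Mo}. For the graphs of \cite{LPS} the constant $4/3$ is exact \cite{BB}. To our knowledge, no larger constant has been established for any $d$, whether or not the graphs are required to be Cayley graphs.

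\begin{thm}\label{main}
Let $q\ge 2$ be a power of $2$, and let $(\Gamma,S)$ be arboreal of degree at most $q+1$. Then for all $n\ge 0$,
\[\sigma^\triangleleft_{\Gamma,S}(n)\le q^{\frac{59}{80}n+302}.\]
In particular, $\gamma_{q+1}\ge 80/59>4/3$. Moreover, $\gamma_d>4/3$ for every $d>2^{59}$, and $\liminf_{d\to\infty}\gamma_d\ge 80/59$.
\end{thm}

Since the estimate is uniform in $q$, we can also fix the girth and let the degree grow. Let $\exn_k(v)$ be the largest number of edges in a graph with $v$ vertices and no cycle of length $\le 2k$. It is $O(v^{1+1/k})$, and Erd\H{o}s's girth conjecture predicts that this is sharp; the conjecture is known for $k=2,3,5$ (see the survey \cite{FS}). For $k\ge 6$, the best lower bound we know of is due to Lazebnik, Ustimenko and Woldar \cite{LUW}. Its exponent is $1+2/(3k-3)$ for odd $k$ and $1+2/(3k-2)$ for even $k$. The next result improves on it for all large $k$, replacing $\frac{2}{3k}$ with $\frac{40}{59k}$ to first order, and also for every even $k\ge 8$.

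\begin{thm}\label{erdos}
For each $k\ge 2$ there is $c_k>0$ such that, for all large $v$,
\[\exn_k(v)\ge c_k\,v^{1+\frac{40}{59k+12080}},\]
and, if $k\ge 8$ is even,
\[\exn_k(v)\ge c_k\,v^{1+\frac{2}{3k-4}}.\]
\end{thm}

As in \cite{BC}, we reduce a linear representation modulo a well-chosen ideal. The constant $4/3$ has a classical explanation, which underlies the constructions above and that of Buser and Sarnak for surfaces \cite{BS}: a matrix of $\SL_2$ that is trivial modulo $N$ has trace $2$ modulo $N^2$. Over $\F_q[t]$, with $N=M^2$ and $\deg M=m$, this produces a quotient of order about $q^{6m}$ and girth at least $8m$.

The new point is that in characteristic $2$ this quotient has a large center, containing all scalars $1+x$ with $M\mid x$. Furthermore, a matrix congruent to such a scalar still has a known trace modulo $N^2$, namely $x^2+x^3$. We therefore divide by a group $A$ of scalars, chosen so that for $x\neq 0$ the top $e$ coefficients of $x^2+x^3$ modulo $N^2$ never all vanish. This costs at most $2e$ in the girth. These coefficients are quadratic over $\F_2$, and by making them imitate norm forms of quadratic extensions we obtain $\#(A)=q^{2e}$, with $m$ close to $21e/4$. The ratio becomes $(8m-2e)/(6m-2e)$, which is close to $80/59$. The proofs below are self-contained and elementary.

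\begin{ex}
Taking $q=2$, we obtain cubic Cayley graphs of girth $>n$ with $O(2^{0.7375n})$ vertices, where \cite{W} gives the exponent $0.75n$. Taking $q=32$, we see that the free group of rank $16$, whose growth with respect to a basis is of order $31^n$, has residual girth $O(31^{0.745n})$. Taking $k=8$, we obtain graphs of girth at least $18$ with $cv^{11/10}$ edges, where \cite{LUW} gives $cv^{12/11}$.
\end{ex}

\begin{rem}
We do not determine $\gamma_d$ for any $d$, and we have no reason to think that $80/59$ is optimal. The method does have a ceiling. The Chevalley--Warning theorem forces $\#(A)\le q^{2e}$, and clearly $\#(A)\le q^m$, so no choice of $M$ and $A$ makes the above estimate exceed $7/5$.
\end{rem}

\section{Preliminaries on traces in characteristic 2}

Let $K$ be a field of characteristic $2$. We expand each $z\in K(t)$ at infinity, writing $z=\sum_j[z]_j\,t^{-j}$. The coefficients $[z]_j$ with $j\ge 1$ only depend on $z$ modulo $K[t]$. We will often use that
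\[ [z^2]_{2j}=[z]_j^2\qquad\text{and}\qquad[z^2]_{2j+1}=0.\]

\begin{lem}\label{trace}
Let $N,x\in K[t]$, where $N\neq 0$ divides $x^2$. If $g\in\SL_2(K[t])$ is congruent to $(1+x)I$ modulo $N$, then
\[\tr g\equiv x^2+x^3\pmod{N^2}.\]
\end{lem}
\begin{proof}
Put $a=1+x$. All entries of $g+aI$ are divisible by $N$, so $N^2$ divides
\[\det(g+aI)=1+a\tr g+a^2=x^2+a\tr g.\]
Multiplying by $a$, we see that $N^2$ divides $x^2+x^3+(1+x^2)\tr g$. Finally, $\tr g\equiv 2a=0$ modulo $N$, so $N^2$ divides $x^2\tr g$.
\end{proof}

\begin{cor}\label{degree}
In the situation of Lemma \ref{trace}, suppose that $\tr g\neq 0$, and let $e\ge 1$. Assume either that $N$ divides $x$, or that $[(x^2+x^3)/N^2]_j\neq 0$ for some $1\le j\le e$. Then $\deg\tr g\ge 2\deg N-e$.
\end{cor}
\begin{proof}
In the first case $N^2$ divides $\tr g$. In the second case $[(\tr g)/N^2]_j\neq 0$, so $\deg\tr g-2\deg N\ge -j$.
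\end{proof}

From now on $q\ge 2$ is a power of $2$ and $R=\F_q[t]$. A bar denotes the automorphism of $\F_{q^2}[t]$ that raises the coefficients to the power $q$. The matrices
\[\begin{pmatrix}\alpha&(t+1)\beta\\ t\bar\beta&\bar\alpha\end{pmatrix},\qquad \alpha,\beta\in\F_{q^2}[t],\]
form an $R$-algebra $\OO$, which is free of rank $4$ as a module. The trace and determinant map $\OO$ to $R$, and the trace is surjective. The elements of determinant $1$ form a group $\OO^1$, because $g(g+(\tr g)I)=(\det g)I$. The next lemma is a variant of Morgenstern's construction for even $q$ \cite{Mo}.

\begin{lem}\label{rep}
Let $(\Gamma,S)$ be arboreal of degree at most $q+1$, and let $\Gamma^+$ be the subgroup of index $2$ consisting of the elements of even length. There are a homomorphism $\rho:\Gamma^+\to\OO^1$ and matrices $X_s\in\OO$, for $s\in S$, such that:
\begin{enumerate}
\item $X_sX_{s^{-1}}=(t+1)I$ and $\rho(sgs^{-1})=X_s\rho(g)X_s^{-1}$ for all $s\in S$ and $g\in\Gamma^+$;
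\item if $g\in\Gamma^+$ is nontrivial, then $\tr\rho(g)\neq 0$ and $|g|\ge 2\deg\tr\rho(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U=\{u\in\F_{q^2}:u\bar u=1\}$, a group of odd order $q+1$. For $u\in U$, consider the following elements of $\OO$:
\[D_u=\begin{pmatrix}u&0\\0&\bar u\end{pmatrix},\qquad Y=\begin{pmatrix}t+1&t+1\\t&t+1\end{pmatrix}.\]
We have $\det Y=t+1$ and
\[YD_uY=(t+1)\begin{pmatrix}(t+1)u+t\bar u&(t+1)(u+\bar u)\\ t(u+\bar u)&tu+(t+1)\bar u\end{pmatrix}\in(t+1)\OO^1.\]
In particular $Y^2=(t+1)I$. Choose an injection $s\mapsto u(s)$ from $S$ to $U$, and put $X_s=D_{u(s)}YD_{u(s^{-1})}^{-1}$. Then $X_sX_{s'}\in(t+1)\OO^1$ for all $s,s'\in S$, and $X_sX_{s^{-1}}=(t+1)I$. Define
\[\rho(s_1\cdots s_{2\ell})=(t+1)^{-\ell}X_{s_1}\cdots X_{s_{2\ell}}.\]
The right-hand side does not change when a subword $ss^{-1}$ is inserted or deleted. So $\rho$ is a well-defined homomorphism, and (1) holds.

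To prove (2), we can use (1) to replace $g$ with a shortest conjugate in $\Gamma$. Then $g=s_1\cdots s_{2\ell}$ with $|g|=2\ell\ge 2$ and $s_{i+1}\neq s_i^{-1}$ for all $i$ modulo $2\ell$. Hence $v_i=u(s_i^{-1})^{-1}u(s_{i+1})$ is different from $1$, and so $v_i+\bar v_i\neq 0$, as $U$ has odd order. Now
\[(t+1)^\ell\tr\rho(g)=\tr(YD_{v_1}YD_{v_2}\cdots YD_{v_{2\ell}}).\]
The coefficient of $t$ in $Y$ is the matrix $J$ whose four entries equal $1$. It satisfies $JD_vJ=(v+\bar v)J$ and $\tr(JD_v)=v+\bar v$. So the right-hand side has degree $2\ell$, with leading coefficient $\prod_i(v_i+\bar v_i)\neq 0$. Thus $\tr\rho(g)$ has degree exactly $\ell$.
\end{proof}

For nonzero $N\in R$, let $G(N)$ be the group of elements of determinant $1$ in $\OO/N\OO$.

\begin{lem}\label{count}
If $N$ has $r$ distinct monic irreducible factors, then $G(N)$ has order at most $2^rq^{3\deg N}$.
\end{lem}
\begin{proof}
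By the Chinese remainder theorem, we can assume that $N$ is a power of an irreducible polynomial $\Pi$. Let $p=q^{\deg\Pi}$ be the order of the field $R/\Pi R$. The group $G(\Pi)$ is the zero set of $\det-1$, a nonzero polynomial of degree $\le 2$ in four variables over this field. So it has at most $2p^3$ elements. For $j\ge 1$, the kernel of $G(\Pi^{j+1})\to G(\Pi^j)$ consists of the elements $I+\Pi^jX$, where $X\in\OO/\Pi\OO$ has trace zero. Since the trace is surjective, this kernel has order $p^3$.
\end{proof}

\section{Preliminaries on rational functions over finite fields}

\begin{lem}\label{window}
Let $P\in R$ have degree $n\ge 1$. Then $\eta\mapsto([\eta/P]_1,\dots,[\eta/P]_n)$ induces a linear bijection from $R/PR$ to $\F_q^n$.
\end{lem}
\begin{proof}
If $\eta\neq 0$ has degree $<n$, then $[\eta/P]_j\neq 0$ for $j=n-\deg\eta$. So the map is injective, and both spaces have dimension $n$.
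\end{proof}

In the rest of this section, $h\ge 5$ is an integer coprime to $6$. Choose irreducible polynomials $P,Q\in R$ of degrees $2h$ and $h$, and put
\begin{equation}\label{defM}
M=P^2\,Q^5\,t^{(3h+1)/2},\qquad\text{so that}\qquad \deg M=\frac{21h+1}{2}.
\end{equation}
We identify the elements of the fields $R/PR$ and $R/QR$ with their representatives of degree $<2h$ and $<h$ respectively; this is compatible with addition. For $z\in M^{-1}R$, define
\[\Phi(z)=z^2+M^2z^3.\]
Since $(z+z')^3=z^3+z^2z'+zz'^2+z'^3$, the class of $\Phi(z)$ modulo $R$ only depends on the class of $z$ modulo $R$. For the same reason, if $M=M_1M_2$, then
\begin{equation}\label{add}
\Phi(z+z')\equiv\Phi(z)+\Phi(z')\pmod R\qquad\text{for }z\in M_1^{-1}R,\ z'\in M_2^{-1}R.
\end{equation}

We look for a large additive group on whose nonzero elements $[\Phi]_1,\dots,[\Phi]_{2h}$ have no common zero. The factor $P^2$ takes care of the odd indices, and the rest of $M$ takes care of the even ones.

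\begin{lem}\label{odd}
There is an additive map $z_1:R/PR\to P^{-2}R$ such that, for every $\xi\neq 0$, we have $[\Phi(z_1(\xi))]_j\neq 0$ for some odd $j$ with $1\le j\le 2h$.
\end{lem}
\begin{proof}
Let $E=R/PR$, and let $E_0$ be its subfield of order $q^h$. Let $V$ be the set of $\eta\in E$ such that $[\eta/P]_j=0$ for all odd $j$ with $1\le j\le 2h$. By Lemma \ref{window}, it has $q^h$ elements. As $E_0^\times$ has $q^h+1$ cosets in $E^\times$, one of them, say $\omega E_0^\times$, is disjoint from $V$.

Put $c=M/P^2$, which is invertible in $E$. Given $\xi\in E$, define $u,y\in E$ by the equations $c^2u^4=\xi$ and $y=\omega\,\xi^{q^h}$. Both depend additively on $\xi$, and hence so does
\[z_1(\xi)=\frac{u^2}{P^2}+\frac{y}{P}.\]
Expanding the cube, we find
\[M^2z_1(\xi)^3=c^2\Big(\frac{u^6}{P^2}+\frac{u^4y}{P}+u^2y^2+Py^3\Big).\]
Therefore
\[\Phi(z_1(\xi))\equiv\Big(z_1(\xi)+\frac{cu^3}{P}\Big)^2+\frac{c^2u^4y}{P}\pmod R.\]
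The square does not contribute to the coefficients of odd index. If $\xi\neq 0$, the class of $c^2u^4y$ in $E$ is $\omega\,\xi^{q^h+1}\in\omega E_0^\times$, which is not in $V$.
\end{proof}

\begin{lem}\label{even}
There is an additive map $z_2:(R/QR)^2\to(P^2/M)R$ such that, for every $(x,y)\neq(0,0)$, the coefficients $[\Phi(z_2(x,y))]_j$ with $1\le j\le 2h$ vanish for all odd $j$, but not for all even $j$.
\end{lem}
\begin{proof}
Put $c=M/Q^5$, which is coprime to $Q$. We first claim that there are $f\in R$ and $\varepsilon\in\F_q^\times$ with
\[c^2f^3\equiv\varepsilon\pmod{Q^5}.\]
The group $(R/Q^5R)^\times$ is abelian of order $(q^h-1)q^{4h}$, so it suffices to check that the index of $\F_q^\times$ in it is coprime to $3$; the cube map is then bijective on the quotient. This index is $q^{4h}(1+q+\dots+q^{h-1})$. The sum is congruent to $h$ modulo $3$ if $q\equiv 1$, and to $1$ if $q\equiv -1$, since $h$ is odd. This proves the claim.

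Choose $\nu\in R$ such that $T^2+T+\nu$ has no root in $R/QR$. For $x,y\in R$ of degree $<h$, define
\[w=\frac{fx}{Q^5}+\frac{y^2}{Q^2},\qquad w'=\sum_{i=1}^{h}\Big[w+\frac{cf(x^2+\nu y^2)}{Q}\Big]_i\,t^{-i},\]
and $z_2(x,y)=w+w'$. This is additive in $(x,y)$, and its denominator divides $Q^5t^h$, hence divides $M/P^2$. We have
\[M^2w^3=c^2\Big(\frac{f^3x^3}{Q^5}+\frac{f^2x^2y^2}{Q^2}+fxy^4Q+y^6Q^4\Big)\equiv\frac{\varepsilon x^3}{Q^5}+\Big(\frac{cfxy}{Q}\Big)^2\pmod R.\]
Since $Q^{10}t^{3h}$ divides $M^2$, the three other terms in the expansion of $M^2(w+w')^3$ belong to $R$. Thus
\[\Phi(z_2(x,y))\equiv\frac{\varepsilon x^3}{Q^5}+\Big(w+w'+\frac{cfxy}{Q}\Big)^2\pmod R.\]
The first term has degree less than $3h-5h=-2h$, so it does not contribute to the coefficients of index $\le 2h$. Hence those of odd index vanish. For $1\le i\le h$, the definition of $w'$ gives
\[ [\Phi(z_2(x,y))]_{2i}=\Big[\frac{cf(x^2+xy+\nu y^2)}{Q}\Big]_i^2.\]
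If $(x,y)\neq(0,0)$, the numerator is nonzero modulo $Q$, by the choice of $\nu$. By Lemma \ref{window}, one of these $h$ coefficients is nonzero.
\end{proof}

\begin{cor}\label{aniso}
There is a subgroup $Z$ of $M^{-1}R/R$, of order $q^{4h}$, such that every nonzero $z\in Z$ satisfies $[\Phi(z)]_j\neq 0$ for some $1\le j\le 2h$.
\end{cor}
\begin{proof}
The map $(\xi,x,y)\mapsto z=z_1(\xi)+z_2(x,y)$ is additive, and its domain has order $q^{4h}$. By (\ref{add}), we have $\Phi(z)\equiv\Phi(z_1(\xi))+\Phi(z_2(x,y))$ modulo $R$. Suppose that $[\Phi(z)]_j=0$ for all $1\le j\le 2h$. The second summand does not contribute for odd $j$, so Lemma \ref{odd} gives $\xi=0$. Then Lemma \ref{even} gives $(x,y)=(0,0)$. In particular the map is injective modulo $R$, and we let $Z$ be its image.
\end{proof}

\section{Conclusion of the proofs}

\begin{prop}\label{quotient}
Let $(\Gamma,S)$ be arboreal of degree at most $q+1$, and let $h\ge 5$ be coprime to $6$. Then $\Gamma$ has a normal subgroup of index at most $16\,q^{59h+3}$ whose nontrivial elements have length at least $80h+4$.
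\end{prop}
\begin{proof}
Take $M$ as in (\ref{defM}) and $Z$ as in Corollary \ref{aniso}. Put $N=M^2$, so that $\deg N=21h+1$. For $z,z'\in M^{-1}R$ we have
\[(1+Nz)(1+Nz')\equiv 1+N(z+z')\pmod N.\]
In particular $(1+Nz)^2\equiv 1$. So the scalars $(1+Nz)I$ with $z\in Z$ form a central subgroup $A$ of $G(N)$, of order $q^{4h}$.

Take $\rho$ as in Lemma \ref{rep}, and let $H$ be the kernel of the induced homomorphism $\Gamma^+\to G(N)/A$. Since $t+1$ is coprime to $N$, each $X_s$ is invertible in $\OO/N\OO$, and conjugation by it fixes the scalars. By Lemma \ref{rep}(1), the subgroup $H$ is normal in $\Gamma$. As $N$ has three distinct irreducible factors, Lemma \ref{count} gives
\[ [\Gamma:H]\le 2\cdot 8\,q^{3(21h+1)}/q^{4h}=16\,q^{59h+3}.\]

Let $g\in H$ be nontrivial. Then $\rho(g)\equiv(1+x)I$ modulo $N$, where $x=Nz$ and $z\in M^{-1}R$ represents an element of $Z$. Here $M$ divides $x$, so $N$ divides $x^2$, and
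\[\frac{x^2+x^3}{N^2}=\Phi(z).\]
If $z\in R$, then $N$ divides $x$. Otherwise $[\Phi(z)]_j\neq 0$ for some $1\le j\le 2h$. In both cases Corollary \ref{degree} applies with $K=\F_{q^2}$ and $e=2h$. Together with Lemma \ref{rep}(2), it yields
\[|g|\ge 2\deg\tr\rho(g)\ge 2\big(2(21h+1)-2h\big)=80h+4.\qedhere\]
\end{proof}

For small girth, it is better to work with a single coefficient and with a free product of two unipotent groups.

\begin{prop}\label{small}
Let $k\ge 8$ be even, and let $q\ge 4$ be a power of $4$. There is a $q$-regular graph with at most $2q^{3k/2-2}$ vertices and girth at least $2k+2$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the free product of two copies of the additive group $\F_q$. Define $\pi:\Lambda\to\SL_2(R)$ on the first and second factor by
\[a\mapsto\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&0\\bt&1\end{pmatrix}.\]
An element $g$ that is not conjugate into a factor is conjugate to an alternating word $a_1b_1\cdots a_\ell b_\ell$ with $\ell\ge 1$ and nonzero letters. Its translation length on the Bass--Serre tree, which is $q$-regular, is $2\ell$ (see \cite{Se}). The coefficient of $t$ in $\pi(a_ib_i)$ is lower triangular with diagonal $(a_ib_i,0)$. So $\tr\pi(g)$ has degree exactly $\ell$.

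Since $3$ divides $q-1$, some $\theta\in\F_q^\times$ is not a cube. Put $L=(t+1)(t+\theta)$ and $r=k/2-3\ge 1$. Let $B=t^r$ if $r\le 2$, and $B=t+t^{r-2}L$ if $r\ge 3$. Then $B$ has degree $r$ and is divisible by $t$; moreover $B(1)=1$, and $B(\theta)$ is not a cube. Put $N=BL^2$, of degree $k/2+1$.

Let $G$ be the subgroup of $\SL_2(R/NR)$ consisting of the matrices that are upper unitriangular modulo $t$. It has index $q^2-1$, and it contains the image of $\Lambda$. The order of $\SL_2(R/NR)$ is $q^{3\deg N}\prod_\Pi(1-q^{-2\deg\Pi})$, where $\Pi$ ranges over the monic irreducible factors of $N$, one of which is $t$. Hence $\#(G)\le q^{3\deg N-2}$. The scalars $(1+BLy)I$, with $y\in R/LR$, form a central subgroup $A$ of $G$ of order $q^2$. The kernel $H$ of $\Lambda\to G/A$ thus has index at most $q^{3k/2-1}$.

The normal subgroup $H$ meets both factors trivially, so it acts freely on the tree. The quotient is a $q$-regular graph with $2[\Lambda:H]/q\le 2q^{3k/2-2}$ vertices. Its girth is the least translation length $2\ell$ of a nontrivial element $g\in H$.

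For such $g$, we have $\pi(g)\equiv(1+x)I$ modulo $N$, with $x=BLy$ for some $y\in R$. Then $N$ divides $x^2$, and partial fractions give
\[\Big[\frac{x^2+x^3}{N^2}\Big]_1=\Big[\frac{y^2}{L^2}+\frac{By^3}{L}\Big]_1=\frac{y(1)^3+B(\theta)\,y(\theta)^3}{1+\theta}.\]
As $B(\theta)$ is not a cube, this vanishes only if $y(1)=y(\theta)=0$, in which case $N$ divides $x$. Corollary \ref{degree} with $e=1$ gives $\ell\ge 2\deg N-1=k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Among any four consecutive integers, one is coprime to $6$. So there is an integer $h\ge 5$, coprime to $6$, with $n/80\le h\le n/80+5$. Then $80h+4>n$. Since $16\le q^4$, Proposition \ref{quotient} gives
\[\sigma^\triangleleft_{\Gamma,S}(n)\le q^{59h+7}\le q^{\frac{59}{80}n+302}.\]

Now let $3\le d\le q+1$, and apply this to the free product of $d$ groups of order $2$. For every $n\ge 2$ we obtain a $d$-regular Cayley graph of girth $>n$ with at most $q^{59n/80+302}$ vertices. Therefore
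\[\gamma_d\ge\frac{80}{59}\cdot\frac{\log(d-1)}{\log q}.\]
For $d=q+1$ this reads $\gamma_d\ge 80/59$. For arbitrary $d$, choose $q$ with $d-1\le q<2(d-1)$. The second factor then tends to $1$ as $d\to\infty$, and it exceeds $59/60$ as soon as $d-1\ge 2^{59}$. Since $\frac{80}{59}\cdot\frac{59}{60}=\frac43$, the last two assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erdos}]
Suppose that there is a $\delta$-regular graph of girth $>2k$ with at most $v$ vertices. Disjoint copies of it can be placed on at least half of a set of $v$ vertices, so $\exn_k(v)\ge\delta v/4$.

Put $D=59k/40+302=(59k+12080)/40$. For large $v$, let $q$ be the largest power of $2$ with $q^D\le v$. Theorem \ref{main} with $n=2k$ provides such a graph with $\delta=q+1>v^{1/D}/2$. This gives the first bound.

If $k\ge 8$ is even, put $D=(3k-4)/2$, and let $q$ be the largest power of $4$ with $2q^D\le v$. Proposition \ref{small} provides such a graph with $\delta=q>(v/2)^{1/D}/4$. This gives the second bound.
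\end{proof}

\end{document}
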